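# Optimal fusion frames and the sharp bound in the Paulsen problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a dimension-free bound on the distance from a weighted fusion frame to a tight one with the same weights and ranks. It holds below an explicit threshold on the parameters, and the threshold is sharp. As a consequence, the Paulsen problem has the optimal bound $O(\varepsilon d)$ for all parameters, over both $\mathbb R$ and $\mathbb C$. For arbitrary weights and ranks, we prove the majorization conjecture of Massey, Ruiz and Stojanoff, show that smooth strictly convex potentials have no spurious local minima, and bound the distance to the optimal systems.

## 1. Introduction

Let $\mathbb F=\mathbb R$ or $\mathbb C$. The symbol $\|\cdot\|$ denotes the Euclidean or Hilbert–Schmidt norm. Projections are orthogonal, and $P^\perp=I-P$.

Fix a dimension $d$, ranks $1\le k_i\le d$ and weights $w_i>0$ for $1\le i\le m$, scaled so that $\sum_i w_ik_i=d$. A *system* is a tuple $P=(P_i)$ of projections on $\mathbb F^d$ with these ranks. Put

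$$S_P=\sum_i w_iP_i,\qquad \rho(P,Q)^2=\frac12\sum_i w_i\|P_i-Q_i\|^2\le d .$$

These are the weighted fusion frames, or projective reconstruction systems, of [MRS], with $w_i=v_i^2$. We do not require $S_P$ to be invertible. A system is *tight* if $S_P=I$.

Let $\lambda(P)$ be the decreasing eigenvalue vector of $S_P$, and let $\Lambda_r(P)$ be the sum of its first $r$ entries. Majorization $\lambda(Q)\prec\lambda(P)$ means that $\Lambda_r(Q)\le\Lambda_r(P)$ for all $r$.

We address two questions: which systems are best, and how far must a given system move to become one of them?

### Previous results

**Best systems.** Massey, Ruiz and Stojanoff conjectured that one attainable spectrum is majorized by all the others [MRS, Conjecture 7.4]. This was known for rank one [MR] and in the examples of [MRS]. Benedetto and Fickus [BF] showed that the frame potential of unit vectors has no spurious local minima. Needham and Shonkwiler [NS] extended this to complex fusion frames when tight ones exist. The complex quadratic potential also falls within Kirwan's theory of moment maps [K].

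**Distance.** For rank one and equal weights, the second question is the *Paulsen problem*. Suppose that $n\ge d$ and that $v_1,\dots,v_n\in\mathbb F^d$ satisfy

$$(1-\varepsilon)I\le\sum_i v_iv_i^*\le(1+\varepsilon)I,\qquad \Big|\|v_i\|^2-\frac dn\Big|\le\varepsilon\frac dn. \tag{1}$$

How large can the squared distance be to an *equal-norm Parseval frame*, that is, to a family satisfying (1) with $\varepsilon=0$?

After work in [BC, CFM, CC], Kwok, Lau, Lee and Ramachandran [KLLR] proved the bound $O(\varepsilon d^{13/2})$. Hamilton and Moitra [HM] proved $O(\varepsilon d^2)$, the best unrestricted bound I know. The known lower bound is of order $\varepsilon d$. Ramachandran [R] reached that order by smoothed analysis, under restrictions on $n,d,\varepsilon$ as I recall them. I know of no bound of that order for subspaces of arbitrary rank. This account of the literature is from memory.

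### New results

**Theorem A.** *Let $w=\max w_i$ and $k=\max k_i$, and suppose that $w+k/d\le1-\eta$ with $\eta>0$. For every system $P$ there is a tight system $Q$ with*

$$\rho(P,Q)^2\le 10^5\,\eta^{-3}\sqrt d\,\|S_P-I\|.$$

In normalized Hilbert–Schmidt norms, this estimate is independent of the dimension, the ranks and the number of subspaces. The existence of a tight system is part of the conclusion. If $\|S_P-I\|_{\rm op}\le\varepsilon$, the bound is $O_\eta(\varepsilon d)$.

**Theorem B (sharp Paulsen bound).** *There is an absolute constant $C$ such that, for all $n\ge d$ and $\varepsilon>0$, every family satisfying (1) admits an equal-norm Parseval frame $(u_i)$ in $\mathbb F^d$ with*

$$\sum_i\|v_i-u_i\|^2\le C\varepsilon d .$$

The next two theorems hold for all weights and ranks.

**Theorem C (the conjecture of [MRS]).** *There is an attainable spectrum $\lambda^*$, the same over $\mathbb R$ and $\mathbb C$, such that $\lambda^*\prec\lambda(P)$ for every system $P$. If $f$ is $C^1$ and strictly convex on an open interval, then every local minimizer of $\operatorname{tr}f(S_P)$ has spectrum $\lambda^*$ and is a global minimizer.*

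Call a system *optimal* if its spectrum is $\lambda^*$, and write $\Lambda_r^*$ for the partial sums of $\lambda^*$.

**Theorem D.** *For every system $P$ there is an optimal system $Q$ with*

$$\rho(P,Q)^2\le7\sum_{r=1}^{d-1}\big(\Lambda_r(P)-\Lambda_r^*\big)\le7d^{3/2}\|\lambda(P)-\lambda^*\| .$$

Section 7 shows that the orders in Theorems A (for fixed $\eta$), B and D cannot be improved. It also shows that the dimension-free bound fails when $w+k/d=1+1/(4kd)$.

The proof of Theorem A uses neither operator scaling nor random perturbation. We minimize the frame potential plus a distance penalty, and use the second variation to show that the minimizer has at most half the original error.

## 2. Three elementary facts

**Principal angles.** Let $U$ be an isometry, $P=UU^*$, and $Q$ a projection of the same rank. If $\theta_j$ are the principal angles, then $\frac12\|P-Q\|^2=\|Q^\perp P\|^2=\sum\sin^2\theta_j$. The minimum of $\|U-W\|^2$ over isometries $W$ with $WW^*=Q$ is $\sum 2(1-\cos\theta_j)$. Hence

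$$\tfrac12\|P-Q\|^2\le\min_W\|U-W\|^2\le\|P-Q\|^2. \tag{2}$$

In particular, our bounds on $\rho^2$ transfer to the squared metric $d_P^2$ of [MRS] at the cost of a factor 2.

**Variations.** For a system $Q$, put $T_i=\{Z\in M_d(\mathbb F):Z=Q_i^\perp ZQ_i\}$. For $Z_i\in T_i$, conjugating $Q_i$ by $e^{s(Z_i-Z_i^*)}$ gives

$$Q_i(s)=Q_i+s(Z_i+Z_i^*)+s^2(Z_iZ_i^*-Z_i^*Z_i)+O(s^3). \tag{3}$$

**Positive parts.** Let $L,M$ be self-adjoint operators on two finite-dimensional Hilbert spaces, and let $J$ map the second space to the first. Then

$$\|L_+J-JM_+\|\le\|LJ-JM\|. \tag{4}$$

To see this, compare entries in eigenbases and use $|x_+-y_+|\le|x-y|$.

## 3. Proof of Theorem A

Put $K=16000\,\eta^{-3}$.

**Lemma 1.** *Assume the hypothesis of Theorem A. Let $\Delta=\|S_P-I\|>0$ and $\kappa=K\max(1,\sqrt d/\Delta)$. There is a system $Q$ with*

$$\|S_Q-I\|\le\Delta/2,\qquad \rho(P,Q)^2\le\kappa\Delta^2/2 .$$

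**Proof.** By compactness, choose $Q$ minimizing

$$F(Q)=\rho(P,Q)^2+\frac\kappa2\|S_Q-I\|^2 .$$

Comparison with $F(P)$ gives the second inequality. Suppose, for a contradiction, that $\|S_Q-I\|>\Delta/2$. Put

$$H=\kappa(S_Q-I),\qquad \Theta=\sqrt d\,\|H\|.$$

Then

$$\operatorname{tr}H=0,\qquad \Theta\ge Kd/2,\qquad d\,\rho(P,Q)^2\le2\Theta^2/\kappa. \tag{5}$$

Let $T=\bigoplus_iT_i$ be the external orthogonal sum, and let $\Pi_iX=Q_i^\perp XQ_i$ be the projection of $M_d(\mathbb F)$ onto $T_i$. Define $\mathbb F$-linear operators

$$LX=XH-HX,\qquad M=\bigoplus_i\Pi_iL|_{T_i},\qquad J(Z_i)_i=\sum_i\sqrt{w_i}\,Z_i .$$

Here $L$ is self-adjoint on $M_d(\mathbb F)$, $M$ is self-adjoint on $T$, and $J:T\to M_d(\mathbb F)$.

Let $(e_a)$ be an orthonormal eigenbasis of $H$, with eigenvalues $h_a$. Then $L(e_be_a^*)=(h_a-h_b)e_be_a^*$, so

$$\|L_+\|^2=\tfrac12\sum_{a,b}(h_a-h_b)^2=\Theta^2 .$$

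We will derive incompatible upper and lower bounds for $\|L_+J\|$.

**Step 1: the first variation.** Along (3), the coefficient of $s$ in $F$ is $\sum_i w_i\operatorname{tr}[(H-P_i)(Z_i+Z_i^*)]$. It vanishes for all $Z_i$, so $Q_i^\perp HQ_i=Q_i^\perp P_iQ_i$. Therefore

$$\sum_iw_i\|Q_i^\perp HQ_i\|^2\le\rho(P,Q)^2 .$$

On $T_i$, the operator $LJ-JM$ equals $\sqrt{w_i}(1-\Pi_i)L$. For unit vectors $x\in\operatorname{ran}Q_i$ and $y\in\ker Q_i$,

$$(1-\Pi_i)L(yx^*)=yx^*HQ_i^\perp-Q_iHyx^* .$$

The two terms are orthogonal, so the squared norm is $\|Q_i^\perp Hx\|^2+\|Q_iHy\|^2$. Summing over $x$ and $y$ in orthonormal bases gives $d\|Q_i^\perp HQ_i\|^2$. By (4) and (5),

$$\|L_+J-JM_+\|\le\|LJ-JM\|\le\Theta\sqrt{2/\kappa}. \tag{6}$$

**Step 2: the second variation.** The coefficient of $s^2$ in $F$ is nonnegative:

$$\sum_iw_i\operatorname{tr}\big[(H-P_i)(Z_iZ_i^*-Z_i^*Z_i)\big]+\frac\kappa2\Big\|\sum_iw_i(Z_i+Z_i^*)\Big\|^2\ge0 .$$

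We have $\operatorname{tr}[H(Z^*Z-ZZ^*)]=\langle LZ,Z\rangle$ and $\operatorname{tr}[P_i(Z^*Z-ZZ^*)]\le\|Z\|^2$. Also $\|Y+Y^*\|\le2\|Y\|$ for any $Y$. Replacing $Z_i$ by $Z_i/\sqrt{w_i}$, we obtain

$$M\le I+2\kappa J^*J. \tag{7}$$

**Step 3: the upper bound.** Put $t=1+(36/\eta)^2$. Let $B$ and $J_0$ be the restrictions of $M$ and $J$ to the spectral subspace of $M$ for $(t,\infty)$. We claim that

$$\|B\|\le(1+\eta/6)\Theta. \tag{8}$$

We may assume that this subspace is nonzero. By (7), $J_0^*J_0\ge\frac{t-1}{2\kappa}I$. Write $J_0=UR$, with $U$ an isometry and $R>0$. Then

$$R^{-1}(U^*L_+U)R=B+N,\qquad\text{where } N=R^{-1}U^*(L_+J_0-J_0B).$$

By (6), $\|N\|\le2\Theta/\sqrt{t-1}=\eta\Theta/18$. The trace of a square is invariant under similarity, so

$$\Theta^2\ge\|U^*L_+U\|^2=\operatorname{tr}\big[(B+N)^2\big]\ge\|B\|^2-2\|B\|\|N\|-\|N\|^2 .$$

Thus $\|B\|\le\|N\|+\sqrt{\Theta^2+2\|N\|^2}\le\Theta+3\|N\|$, which proves (8).

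Choose an orthonormal eigenbasis of $M$ with each vector in a single $T_i$. A vector in $T_i$ with eigenvalue $\mu$ contributes $w_i\mu_+^2$ to $\|JM_+\|^2$. Since $\sum_i w_i\dim T_i\le d^2$, splitting the eigenvalues at $t$ gives

$$\|JM_+\|^2\le t^2d^2+w\|B\|^2 .$$

Combine this with (5), (6) and (8), using $w<1$ and $t\le1297\eta^{-2}$:

$$\frac{\|L_+J\|}{\Theta}\le\sqrt w+\frac\eta6+\frac{2t}K+\sqrt{\frac2K}<\sqrt w+\frac\eta2. \tag{9}$$

**Step 4: the lower bound.** Put $q_{ia}=\langle Q_ie_a,e_a\rangle$. Then $\sum_aq_{ia}=k_i$ and $s_a:=\sum_iw_iq_{ia}=1+h_a/\kappa$. Since $JJ^*=\sum_i w_i\Pi_i$,

$$\|L_+J\|^2=\sum_{a,b}(h_a-h_b)_+^2\sum_iw_iq_{ia}(1-q_{ib}).$$

For each $i$, symmetry gives

$$\sum_{a,b}(h_a-h_b)_+^2q_{ia}q_{ib}=k_i\sum_aq_{ia}h_a^2-\Big(\sum_aq_{ia}h_a\Big)^2\le k\sum_aq_{ia}h_a^2 .$$

Hence

$$\|L_+J\|^2\ge G-k\sum_as_ah_a^2,\qquad\text{where } G=\sum_{a,b}(h_a-h_b)_+^2s_a. \tag{10}$$

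All real $x,y$ satisfy

$$|x-y|^3\ge|x|^3+|y|^3-3xy(|x|+|y|).$$

Indeed, equality holds for opposite signs, and for $x\ge y\ge0$ the difference is $6xy^2-2y^3\ge0$. The other cases follow by symmetry. Since $\sum_a h_a=0$, this gives $\sum_{a,b}|h_a-h_b|^3\ge2d\sum_a|h_a|^3$. Consequently

$$\begin{aligned}
\sum_{a,b}(h_a-h_b)_+^2h_a&=\frac14\sum_{a,b}(h_a-h_b)^2(h_a+h_b)+\frac14\sum_{a,b}|h_a-h_b|^3\\
&\ge\frac d2\sum_a\big(h_a^3+|h_a|^3\big)=d\sum_a(h_a)_+^3 .
\end{aligned}$$

It follows that

$$G\ge\Theta^2+\frac d\kappa\sum_a(h_a)_+^3\ge\max\Big(\Theta^2,\ d\sum_as_ah_a^2\Big).$$

By (10), $\|L_+J\|^2\ge(1-k/d)G\ge(1-k/d)\Theta^2$. The hypothesis gives $\sqrt{1-k/d}\ge\sqrt w+\eta/2$, so this contradicts (9). ∎

**Proof of Theorem A.** Apply Lemma 1 repeatedly, stopping if a tight system is reached. The errors satisfy $\Delta_j\le2^{-j}\Delta$, and step $j$ has squared length at most $\frac K2\max(\Delta_j^2,\sqrt d\,\Delta_j)$. The step lengths are summable, so the systems converge to a tight system $Q$.

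If $\Delta\le\sqrt d$, then

$$\rho(P,Q)^2\le\frac K2(1-2^{-1/2})^{-2}\sqrt d\,\Delta\le6K\sqrt d\,\Delta .$$

If $\Delta>\sqrt d$, then $\rho(P,Q)^2\le d\le\sqrt d\,\Delta$. ∎

## 4. Proof of Theorem C

Deriving eigenvalue inequalities from intersections of subspaces is classical (Hersch–Zwahlen, Klyachko). The argument below is also guided by the Harder–Narasimhan picture of Atiyah–Bott and Kirwan.

For a pattern of integers $(r;a)=(r;a_1,\dots,a_m)$, let $\mathcal Y(r;a)$ be the set of tuples of subspaces $W_i\subseteq\mathbb C^d$, of dimensions $k_i$, for which some $r$-dimensional subspace meets every $W_i$ in dimension at least $a_i$. This set is Zariski closed, because it is the image of a closed incidence variety under projection along a Grassmannian. We regard real systems as complex ones by complexification.

Call the pattern *universal* if $\mathcal Y(r;a)$ contains every tuple. Otherwise $\mathcal Y(r;a)$ is nowhere dense among the systems over either field. Indeed, in each standard chart it lies in the zero set of a nonzero polynomial, and such a polynomial cannot vanish on an open set of real or complex points.

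For a universal pattern, Ky Fan's maximum principle gives

$$\Lambda_r(P)\ge\sum_iw_ia_i\qquad\text{for every real or complex system }P. \tag{11}$$

Let $Q$ be a local minimizer of $\operatorname{tr}f(S_Q)$, and put $W_i=\operatorname{ran}Q_i$. By the first variation, each $Q_i$ commutes with $f'(S_Q)$. Since $f'$ is injective, each $Q_i$ commutes with the spectral projections $F_1,\dots,F_\ell$ of $S_Q$. Order these so that their eigenvalues satisfy $\sigma_1>\dots>\sigma_\ell$.

Fix $p<\ell$ and put

$$E=F_1+\dots+F_p,\qquad r=\operatorname{rank}E,\qquad a_i=\operatorname{rank}(EQ_i).$$

We show that $(r;a)$ is universal.

**The subspaces $N_i=E^\perp T_iE\subseteq T_i$ are linearly independent in $M_d(\mathbb F)$.** Otherwise $\sum_i w_iZ_i=0$ for some $Z_i\in N_i$, not all zero. Multiplying by suitable spectral projections, we may assume that $Z_i=F_\beta Z_iF_\alpha$ for all $i$, with fixed $\alpha\le p<\beta$. Along (3), the frame operator then has no first-order change, and the potential changes by

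$$s^2\big(f'(\sigma_\beta)-f'(\sigma_\alpha)\big)\sum_iw_i\|Z_i\|^2+o(s^2).$$

This is negative for small $s\neq0$, a contradiction.

**The pattern persists near $Q$.** By independence and taking adjoints, $X\mapsto(Q_i^\perp XQ_i)_i$ maps $\{X:X=E^\perp XE\}$ onto $\bigoplus_iN_i$. For such $X$, and for small $Y_i$ with $E^\perp Y_iE=0$, consider the map

$$(X,Y_1,\dots,Y_m)\longmapsto\big((I+X)(I+Y_i)W_i\big)_i .$$

Its derivative at zero is $(Q_i^\perp(X+Y_i)Q_i)_i$. This is onto $\bigoplus_iT_i$: the variable $X$ supplies $\bigoplus_iN_i$, and $Y_i$ supplies the orthogonal complement of $N_i$ in $T_i$. The image of the map therefore contains an open set of systems. The image lies in $\mathcal Y(r;a)$, as the subspace $(I+X)\operatorname{ran}E$ shows. Hence $(r;a)$ is universal.

**Conclusion.** By (11), $\Lambda_r(P)\ge\sum_iw_ia_i=\Lambda_r(Q)$ at every index $r$ where $\lambda(Q)$ strictly drops. Equality holds at $r=0$ and $r=d$. Between consecutive such indices, $\Lambda_r(Q)$ is affine in $r$ and $\Lambda_r(P)$ is concave. Thus $\lambda(Q)\prec\lambda(P)$ for every real or complex system $P$.

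A minimizer for $f(x)=x^2$ exists over each field by compactness. Majorization is antisymmetric on decreasing vectors, so all the local minimizers considered have one common spectrum $\lambda^*$. They are global minimizers because convex trace functions respect majorization. ∎

**Application to [MRS].** If $\sum k_i\ge d$, some $S_P$ is invertible, and so $\lambda_d^*\ge\lambda_d(P)>0$. After undoing our scaling, $\lambda^*$ is therefore the vector $\lambda_{\mathbf v}$ of [MRS], and their Conjecture 7.4 holds.

Moreover, a $d_P$-local minimizer of their joint potential uses the canonical dual [MRS, Lemma 6.2]. By (2) and continuity of that dual, it gives a local minimizer for $f(x)=x^2+x^{-2}$. So every such local minimizer is global, which [MRS] proved for irreducible systems.

## 5. Proof of Theorem D

For a self-adjoint $h$ and a projection $P=UU^*$, where $U$ is an isometry, let

$$P^h=e^{-h}U(U^*e^{-2h}U)^{-1}U^*e^{-h}. \tag{12}$$

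This is the projection onto $e^{-h}\operatorname{ran}P$. It does not change when a scalar is added to $h$.

The curve $R=P^{sh}$ satisfies $R'=-(R^\perp hR+RhR^\perp)$. If $x$ and $h$ are real diagonal matrices, it follows that

$$\frac d{ds}\operatorname{tr}(xR)=-\sum_{a,b}|R_{ab}|^2(x_a-x_b)(h_a-h_b). \tag{13}$$

The next lemma extends the monotonicity idea of [HM] from vectors to subspaces, with a constant independent of the rank.

**Lemma 2.** *Let $E_r$ project onto the first $r$ vectors of an orthonormal basis, and let $h=\sum_{r=1}^{d-1}g_rE_r$ with $g_r\ge0$. For a projection $P$, put $Q=P^h$ and $t_r=\operatorname{tr}[E_r(P-Q)]$. Then $t_r\ge0$ and*

$$\|P-Q\|^2\le14\sum_rt_r .$$

**Proof.** By (13), no scaling of this form increases $\operatorname{tr}(E_rP)$. These scalings commute. Thus, if we split $h$ into pieces of the same form and apply them in any order, $t_r$ is the sum of the nonnegative drops at each stage.

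*Case 1: every $g_r\le1$.* Put $\varphi(s)=\log\det(U^*e^{-2sh}U)$. Its derivative is $-2\operatorname{tr}(hP^{sh})$, so $\varphi$ is convex by (13). By (12), the principal angles between $P$ and $Q$ satisfy

$$-\log\prod_j\cos^2\theta_j=\varphi(0)+\varphi(1)-2\varphi(\tfrac12).$$

Since $\sin^2\theta\le-\log\cos^2\theta$, we get

$$\tfrac12\|P-Q\|^2\le\tfrac12\big(\varphi'(1)-\varphi'(0)\big)=\sum_rg_rt_r\le\sum_rt_r .$$

*Case 2: every nonzero $g_r$ exceeds 1.* Call these indices *cuts*. They divide matrices into blocks.

Let $r$ be a cut and put $c=e^{-2}$. For any projection $R$, let $x_j$ be the eigenvalues of the compression of $E_r$ to $\operatorname{ran}R$. Then $\|E_r^\perp RE_r\|^2=\sum_jx_j(1-x_j)$. The corresponding eigenvalues for $R^{E_r}$ are $y_j=cx_j/(1-x_j+cx_j)$, and

$$x_j-y_j=(1-c)x_j(1-y_j)\ge(1-c)\max\{x_j(1-x_j),\,y_j(1-y_j)\}.$$

Applying the piece $E_r$ of $h$ first, or last, shows that $\|E_r^\perp PE_r\|^2$ and $\|E_r^\perp QE_r\|^2$ are both at most $t_r/(1-c)$. Hence $\|E_r^\perp(P-Q)E_r\|^2\le5t_r$. The off-diagonal blocks therefore contribute at most $10\sum_rt_r$ to $\|P-Q\|^2$.

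Now consider a diagonal block $D=E_{r'}-E_r$ between consecutive cuts. We allow the endpoints $0$ and $d$, with $t_0=t_d=0$. Put $h'=\sum_{j\le r}g_jE_j$ and $R=P^{h'}$.

The matrix $e^{-h'}$ is at most $I$ and is the identity on $\operatorname{ran}E_r^\perp$. By (12), $E_r^\perp(R-P)E_r^\perp$ is positive semidefinite, and its trace is at most $t_r$. Similarly, a scalar multiple of $e^{-(h-h')}$ is at least $I$ and is the identity on $\operatorname{ran}E_{r'}$. So $E_{r'}(R-Q)E_{r'}$ is positive semidefinite, with trace at most $t_{r'}$.

Thus $D(P-Q)D$ has trace norm at most $t_r+t_{r'}$. Its operator norm is at most 1, so $\|D(P-Q)D\|^2\le t_r+t_{r'}$. Summing over all blocks gives $\|P-Q\|^2\le12\sum_rt_r$.

*General case.* Split $h$ into one piece of each type, with total drops $\tau_1$ and $\tau_2$. Then

$$\|P-Q\|\le\sqrt{2\tau_1}+\sqrt{12\tau_2}\le\sqrt{14(\tau_1+\tau_2)}. \qquad∎$$

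**Proof of Theorem D.** The set of optimal systems is compact. By continuity, we may assume that $P$ avoids the finitely many nowhere dense sets $\mathcal Y(r;a)$ with nonuniversal pattern. Put $W_i=\operatorname{ran}P_i$. Applying (11) to an optimal system gives

$$\sum_iw_i\dim(V\cap W_i)\le\Lambda^*_{\dim V}\qquad\text{for every subspace }V. \tag{14}$$

Write $P_i=U_iU_i^*$ with $U_i$ isometries, and put $P^h=(P_i^h)_i$. For $\delta>0$, minimize the regularized Kempf–Ness function

$$\sum_iw_i\log\det(U_i^*e^{-2h}U_i)+\delta\|h\|^2$$

over self-adjoint $h$. A minimizer exists, because the first term is at least $-2d\|h\|$.

Vary $e^{-2h}$ along $e^{-h}(I+sY)e^{-h}$, with $Y$ self-adjoint. The derivative at $s=0$ is $\operatorname{tr}[Y(S_{P^h}-\delta h)]$. So at the minimizer,

$$\xi_\delta:=S_{P^h}=\delta h .$$

Apply Lemma 2 to each $P_i$, in an eigenbasis of $h$ with decreasing eigenvalues. In this basis, $\operatorname{tr}(E_r\xi_\delta)=\Lambda_r(P^h)\ge\Lambda_r^*$ and $\operatorname{tr}(E_rS_P)\le\Lambda_r(P)$. Hence

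$$\rho(P,P^h)^2\le7\sum_r\big(\Lambda_r(P)-\Lambda_r^*\big).$$

Let $Q$ be a limit of these systems along a sequence $\delta\to0$, and put $\xi=S_Q$. It remains to show that $Q$ is optimal.

By (13), the function $s\mapsto\operatorname{tr}(\xi_\delta S_{P^{s\xi_\delta}})$ is nonincreasing. It equals $\|\xi_\delta\|^2$ at $s=1/\delta$. Passing to the limit gives

$$\operatorname{tr}(\xi S_{P^{s\xi}})\ge\|\xi\|^2\qquad\text{for all }s\ge0 .$$

Write $\xi=\sum_{r=1}^d(\xi_r-\xi_{r+1})E_r$ in an eigenbasis with decreasing eigenvalues, where $\xi_{d+1}=0$. Whenever $\xi_r>\xi_{r+1}$,

$$\lim_{s\to\infty}\operatorname{tr}(E_rP_i^{s\xi})=\dim(\operatorname{ran}E_r\cap W_i).$$

To see this, take a basis of $W_i$ adapted to these intersections. After applying $e^{-s\xi}$ and rescaling, each basis vector tends to its nonzero eigenspace component of lowest eigenvalue, and these components are linearly independent.

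Now (14) gives

$$\|\xi\|^2\le\sum_r(\xi_r-\xi_{r+1})\Lambda_r^*=\sum_r\xi_r\lambda_r^*\le\|\xi\|\,\|\lambda^*\|.$$

So $Q$ minimizes $\operatorname{tr}S_Q^2$, and it is optimal by Theorem C. The second inequality of Theorem D follows from Cauchy–Schwarz. ∎

## 6. Proof of Theorem B

All implied constants in this section are absolute. Equal-norm Parseval frames exist over both fields for all $n\ge d$, by the Schur–Horn theorem. If $\varepsilon>1/2$, any such frame is within squared distance $2(1+\varepsilon)d+2d\le10\varepsilon d$. So in each case below we may assume $\varepsilon\le1/2$.

**The case $n\ge2d$.** Rescale each $v_i$ to have squared norm $d/n$. This moves the family by squared distance at most $\varepsilon^2d$. The resulting rank-one system has $w_i=d/n\le1/2$ and $\|S_P-I\|_{\rm op}\le4\varepsilon$.

If $d\ge3$, Theorem A with $\eta=1/6$ gives a tight $Q$ with $\rho(P,Q)^2=O(\varepsilon d)$. If $d\le2$, Theorem D gives the same conclusion, since $\lambda^*=(1,\dots,1)$. By (2), we can choose vectors $u_i\in\operatorname{ran}Q_i$ of squared norm $d/n$ with $\sum_i\|v_i-u_i\|^2=O(\varepsilon d)$.

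**The case $d\le n<2d$.** We use Naimark complements, as in [CC]. Let $V$ be the matrix with rows $v_i^*$, and put $U=V(V^*V)^{-1/2}$. Then $\|U-V\|^2\le\varepsilon^2d$. If $n=d$, the matrix $U$ is unitary and we are done.

Otherwise put $d'=n-d$. The diagonal entries of $R=UU^*$ are within $4\varepsilon d/n$ of $d/n$. Write $R^\perp=U'U'^*$ with $U'$ an $n\times d'$ isometry. The rows of $U'$ give a family satisfying (1) in dimension $d'$, with $\varepsilon'=4\varepsilon d/d'$.

Since $n\ge2d'$, the cases already treated apply to this family. Together with (2), they give a rank-$d'$ projection $R'$ with constant diagonal and

$$\|R^\perp-R'\|^2=O(\varepsilon'd')=O(\varepsilon d).$$

By (2) again, there is an isometry $W$ with $WW^*=I-R'$ and $\|U-W\|^2=O(\varepsilon d)$. Its rows give the required frame. ∎

## 7. Sharpness

### The order in Theorems A and B

This is a standard type of example. Let $d\ge4$ be even, and let $E$ be a projection of rank $d/2$. Take a rational $\varepsilon\in(0,1/2]$ and a large $n$ such that $n_\pm=(1\pm\varepsilon)n/2$ are integers.

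Choose $n$ vectors of squared norm $d/n$, with $n_+$ of them forming a tight frame for $\operatorname{ran}E$ and the other $n_-$ a tight frame for $\ker E$. Then $S_P=(1+\varepsilon)E+(1-\varepsilon)E^\perp$. So (1) holds and $\sqrt d\,\|S_P-I\|=\varepsilon d$.

For any tight $Q$, summing over the first group gives

$$\rho(P,Q)^2\ge\frac dn\sum_{i\le n_+}\operatorname{tr}(Q_iE^\perp)\ge\frac{n_+d}n-\frac d2=\frac{\varepsilon d}2 .$$

By (2), the same lower bound holds for the vectors.

### The threshold in Theorem A and the order in Theorem D

We use the known rigidity of four projections with scalar sum (see [KRS]) and include the short proof. Let $d=2k+1$ and $m=4$, with all ranks equal to $k$ and all weights equal to $w=d/(4k)$. Then

$$w+\frac kd=1+\frac1{4kd}.$$

Suppose that $Q$ is tight. The matrices $A=Q_1+Q_2$ and $A'=Q_3+Q_4$ are singular, and $A+A'=(2-2/d)I$. By the principal-angle decomposition, the part of each spectrum in $(0,2)$ is invariant under $x\mapsto2-x$.

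Hence, if $2j/d$ is an eigenvalue of one of these matrices and $0\le j\le d-2$, then $2(j+1)/d$ is an eigenvalue of the other. By induction, both have spectrum $\{2j/d:0\le j<d\}$. Therefore

$$\|Q_1+Q_2-I\|^2=\big(\tfrac13+o(1)\big)d. \tag{15}$$

For $z\in[0,2]$, the matrix $D(z)=\operatorname{diag}(2-z,z)$ is a sum of two real rank-one projections. Given $0=z_0\le z_1\le\dots\le z_d=2$, there is thus a system with

$$P_1+P_2=0\oplus\bigoplus_{j=1}^kD(z_{2j}),\qquad P_3+P_4=\bigoplus_{j=1}^kD(z_{2j-1})\oplus0 .$$

The sum $\sum_iP_i$ is diagonal, with entries $2-(z_j-z_{j-1})$. The choice $z_j=2j/d$ shows that tight systems exist.

Choose instead $z_j=2(j/d)^2$. Then $\|S_P-I\|_{\rm op}\le2/d$, while

$$\frac1d\|P_1+P_2-I\|^2\longrightarrow\int_0^1(2u^2-1)^2\,du=\frac7{15}.$$

Comparing with (15), there is an absolute $c>0$ such that, for large $d$ and every tight $Q$,

$$\rho(P,Q)^2\ge cd,\qquad\text{although}\qquad\sqrt d\,\|S_P-I\|\le2 .$$

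So the threshold 1 in Theorem A cannot be increased, and the factor $d^{3/2}$ in Theorem D cannot be reduced. When tight systems exist and the operator-norm error is $\varepsilon$, the best bound linear in $\varepsilon$ is therefore of order $\varepsilon d$ under the hypothesis of Theorem A, and of order $\varepsilon d^2$ for unrestricted fusion frames.
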